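\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defi*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\db}{\bar\partial}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Harmonic measure on infinitely connected basins\\ of rational and transcendental maps}
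\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that harmonic measure on the boundary of an infinitely connected attracting or parabolic basin of a rational map has dimension smaller than $1$, and smaller than the hyperbolic dimension of that boundary. Nothing is assumed about the critical orbits. The same holds for attracting basins of transcendental meromorphic functions of finite order with finitely many singular values. The proof rests on the construction of generic inverse branches on domains whose boundary lies inside the basin. As an application, and using known results for finitely connected components, harmonic measure of a Fatou component of a rational map has the dimension of the Julia set only if the latter is a circle or a circular arc.
\end{abstract}

\section{Introduction}

Harmonic measure on the boundary of a plane domain $U$ is carried by a small set. Its dimension
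\[\dim\omega_U=\inf\{\dim_H E\colon \omega_U(E)=1\}\]
equals $1$ when $U$ is simply connected \cite{Mak}, and it never exceeds $1$ \cite{JW}. When $U$ is a Fatou component, one expects it to be strictly smaller than the dimension of $\partial U$, apart from a short list of exceptions. This phenomenon is called \emph{dimension drop}. It does not follow from metric regularity alone, since harmonic measure is comparable to Hausdorff measure on some Ahlfors regular Cantor sets \cite{DJJ}.

For simply connected basins of rational maps the picture is complete. Unless it is a circle or a circular arc, the boundary has dimension larger than $1$. For attracting basins this goes back to Przytycki, Urba\'nski and Zdunik \cite{PUZ,Zdu91,Prz06}. For parabolic basins it was recently proved by Gao and Xu \cite{GX}. All these proofs compare the map with a Blaschke product by means of a Riemann map.

An attracting or parabolic basin which is not simply connected is infinitely connected, and no Riemann map is available. The corresponding problem has two parts.

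\begin{question*}
Let $U$ be an infinitely connected attracting or parabolic basin. Is $\dim\omega_U<1$? Is $\dim\omega_U<\dim_H\partial U$?
\end{question*}

Both answers are positive for the basin of infinity of a polynomial, because harmonic measure is then the measure of maximal entropy \cite{Prz85,Zdu90}. This identification is lost for other maps. The first inequality was proved by Carleson for self-similar Cantor sets \cite{Car}, and by Zdunik for generalized polynomial-like maps \cite{Zdu97}. Work on the second has concentrated on uniformly expanding systems which are affine or lie on an analytic curve \cite{MV,Vol92,Vol93,UZ}; see \cite{BZ} and \cite[Conj.~2.8]{Vol22} for general Cantor repellers.

The goal of this paper is to answer both parts of the question for every rational map, and for a large class of transcendental maps. In this generality there is no uniform expansion. Critical orbits may be dense in $\partial U$, and $\partial U$ may contain continua which also bound other Fatou components. The natural invariant measure of a parabolic basin is infinite, and a transcendental map may have infinite degree on its basin.

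To deal with these difficulties we use the idea behind Jov\'e's Pesin theory for simply connected Fatou components \cite{Jov}. One takes harmonic measure as the invariant measure and passes to Rokhlin's natural extension. One then discards the backward orbits which come close to singular values, by summing their harmonic measures. First returns take care of the parabolic case. We carry this out with round disks replaced by domains whose boundary lies in $U$. On such domains the surviving inverse branches distort harmonic measure by a bounded factor.

\subsection*{Statement of results}

We write $f^\#$ for the norm of the derivative in the spherical metric, and $\mathcal H^s$ for Hausdorff measure. A compact forward invariant set is \emph{hyperbolic} if $(f^n)^\#>1$ on it for some $n$. The \emph{hyperbolic dimension} $\dim_{\rm hyp}\partial U$ is the supremum of the Hausdorff dimensions of hyperbolic subsets of $\partial U$. It is at most $\dim_H\partial U$.

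\begin{maintheorem}\label{A}{\bf (Dimension drop for rational maps)}
Let $f$ be a rational map of degree at least $2$, and let $U$ be an invariant attracting or parabolic basin which is not simply connected. Then $s=\dim\omega_U$ satisfies
\[0<s<\min\{1,\ \dim_{\rm hyp}\partial U\}.\]
Moreover, $\omega_U$ is singular with respect to $\mathcal H^s$, and it vanishes on every set of dimension smaller than $s$.
\end{maintheorem}

Periodic basins are covered by passing to an iterate. For transcendental maps we need the Lyapunov exponent to be finite.

\begin{maintheorem}\label{B}{\bf (Dimension drop for transcendental maps)}
Let $f\colon\C\to\Ch$ be a transcendental meromorphic function with finitely many singular values, and let $U$ be an invariant attracting basin which is not simply connected. Assume that $\log^+f^\#\in L^1(\omega_U)$, which is always the case if $f$ has finite order. Then the conclusions of Theorem \ref{A} hold.
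\end{maintheorem}

Both theorems are reduced to a statement about the following objects.

\begin{defi*}{\bf (Conformal system)}
Let $D\subset\C$ be a bounded simply connected domain, and let $K\subset D$ be a uniformly perfect compact set with connected complement. Let $\omega$ be the harmonic measure of $\Ch\smallsetminus K$ at $\infty$. A \emph{conformal system} on $(D,K)$ is a finite or countable family of univalent maps $\phi_i\colon D\to D$ such that, with $K_i=\phi_i(K)$,
\begin{enumerate}[label=(S\arabic*)]
\item the sets $\phi_i(D)$ are pairwise disjoint and lie in a fixed compact subset of $D$;
\item $\phi_i^{-1}(K)=K$ for every $i$;
\item $\sum_i\omega(K_i)=1$;
\item $\sum_i\omega(K_i)\,|\log\diam K_i|<\infty$.
\end{enumerate}
\end{defi*}

The sets $K_i$ only have to cover $K$ up to harmonic measure zero. In particular, $K$ may contain continua and may have interior.

\begin{maintheorem}\label{C}{\bf (Harmonic measure of conformal systems)}
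For every conformal system, $s=\dim\omega$ lies in $(0,1)$, and some finite subfamily has a limit set of Hausdorff dimension larger than $s$. Moreover, $\omega$ is singular with respect to $\mathcal H^s$, and it vanishes on every set of dimension smaller than $s$.
\end{maintheorem}

Finite families, which define Cantor repellers, are allowed in this statement. Our concern is with infinite families, since these are what non-hyperbolic and transcendental maps produce.

\subsubsection*{Application. Arbitrary Fatou components of rational maps}

Combining Theorem \ref{A} with \cite{Mak,Prz06,GX} gives a statement with no assumption on the topology of the component.

\begin{maincor}\label{D}{\bf (Harmonic measure on Julia sets)}
Let $U$ be a Fatou component of a rational map $f$ of degree at least $2$. Then $\dim\omega_U=1$ if $U$ is finitely connected, and $\dim\omega_U<1$ otherwise. If the Julia set $\mathcal J(f)$ is neither a circle nor a circular arc, then
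\begin{enumerate}[label={\em(\alph*)}]
\item $\dim\omega_U<\dim_H\mathcal J(f)$;
\item $\dim\omega_U<\dim_H\partial U$ whenever $U$ is a periodic attracting or parabolic basin.
\end{enumerate}
\end{maincor}

\begin{remark*}
Several ingredients besides \cite{Jov} come from earlier work. Nice domains and inducing are standard in complex dynamics \cite{RL,Dob}, and they are combined with Kac's formula for simply connected parabolic basins in \cite{GX}. Invariant measures on parabolic basins go back to \cite{DM}. The bound $s<1$ uses Carleson's integral formula \cite{Car,JW}. The reduction to two harmonic functions with a real analytic ratio is due to Makarov and Volberg \cite{MV,Vol93}. Lemma \ref{pair} and the treatment of sets on a line follow \cite[Sect.~3]{Vol22}, and affine systems were treated in \cite{Vol92,UZ}. Schwarz functions were used for a related problem on simply connected domains in \cite{VV}. We do not treat parabolic basins of transcendental maps, or infinite singular sets.
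\end{remark*}

\begin{notation*}
$D(x,r)$ is a Euclidean disk, and $[\,\cdot\,]_\alpha$ is the H\"older seminorm. Positive constants $c,C$ may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.
\end{notation*}

{\bf Structure of the paper.} Section \ref{s2} collects the preliminaries, and Section \ref{s3} describes the basins and their invariant measures. In Section \ref{s4} we construct the inverse branches and deduce Theorems \ref{A} and \ref{B} from Theorem \ref{C}. The latter is proved in Section \ref{s5}, up to a rigidity statement which occupies Section \ref{s6}. Corollary \ref{D} is proved in Section \ref{s7}.

\section{Preliminaries}\label{s2}

\subsection{Distortion and regularity estimates}

We use Koebe's theorem in the following form. If $\phi\colon D\to\C$ is univalent and $x,y$ lie in a fixed compact subset of $D$, then
\[|\phi'(x)|\asymp|\phi'(y)|,\qquad |\phi(x)-\phi(y)|\asymp|\phi'(x)||x-y|,\qquad \phi(D)\supset D(\phi(x),c|\phi'(x)|),\]
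with constants independent of $\phi$.

Let $0<\alpha<1$, and let $g\in C^\alpha$ be supported in a disk of radius $r$. Its Beurling transform $\mathcal Sg$ satisfies
\begin{equation}\label{beur}
\db\mathcal Sg=\partial g,\qquad \|\mathcal Sg\|_\infty+r^\alpha[\mathcal Sg]_\alpha\le Cr^\alpha[g]_\alpha .
\end{equation}
By Weyl's lemma, a distribution $E$ with $\db E=\partial g$ and $g\in C^\alpha_{\rm loc}$ therefore belongs to $C^\alpha_{\rm loc}$. Similarly, $\db R\in C^\alpha_{\rm loc}$ implies $R\in C^1$. See \cite[Chap.~4]{AIM}.

\subsection{Harmonic measure and uniformly perfect sets}

A compact set $K$ with at least two points is \emph{uniformly perfect} if the annuli in its complement which separate $K$ have bounded moduli. If the complement is connected, this holds as soon as its homotopically non-trivial closed curves have hyperbolic length bounded below. The property passes to non-empty clopen subsets, and to images under conformal maps defined near $K$. It is equivalent to a capacity density condition \cite{Pom}, which gives the next estimate \cite{Anc}.

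\begin{lemma}\label{holder}{\bf (H\"older decay)}
Let $K$ be uniformly perfect. There exist $\alpha\in(0,1)$ and $C$ with the following property. If $x\in K$, $r$ is small, and $v\le1$ is subharmonic in $D(x,r)$ with $v\le0$ on $K$, then $v(z)\le C(|z-x|/r)^\alpha$.
\end{lemma}

In particular, the complement of $K$ is regular for the Dirichlet problem, and harmonic measure satisfies $\omega(D(x,r))\le Cr^\alpha$. If $u\ge0$ is continuous, vanishes on $K$ and is harmonic elsewhere, then
\begin{equation}\label{hol}
[u]_{\alpha,D(x,2r)}\le Cr^{-\alpha}\sup_{D(x,4r)}u .
\end{equation}
Such a function $u$ is subharmonic, by the sub-mean value inequality. We write $\mu_u=\frac1{2\pi}\Delta u$ for its Riesz measure. The Riesz measure of the Green function, extended by zero and taken away from its pole, is the harmonic measure.

Let now $K$ be a uniformly perfect compact subset of a simply connected hyperbolic domain $D$, and assume that $K$ has connected complement. Then $D\smallsetminus K$ is connected. Denote by $\PP(D,K)$ the class of continuous functions on $D$ which vanish on $K$ and are positive and harmonic on $D\smallsetminus K$. Their Riesz measures have support $\partial K$.

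\begin{lemma}\label{comp}{\bf (Comparison)}
Let $u,v\in\PP(D,K)$.
\begin{enumerate}[label={\em(\alph*)}]
\item If $u\le v$ near $K$, then $\mu_u\le\mu_v$.
\item If $\mu_u(K)=\mu_v(K)=1$, then $\mu_u\asymp\mu_v$, and $u\asymp v$ on each compact subset of $D$, with constants independent of $u$ and $v$. The functions normalized in this way form a compact family.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the function $v-u$ is subharmonic near $K$. For (b), take a Jordan curve in $D\smallsetminus K$ surrounding $K$ and the given compact set, and a point $z_0\in D\smallsetminus K$. Harnack's inequality gives $u/u(z_0)\asymp v/v(z_0)$ on the curve, and the maximum principle gives the same inside it. By (a), the Riesz measures of these two functions are comparable. Taking total masses, $u(z_0)\asymp v(z_0)$. Compactness follows from \eqref{hol} and Harnack's inequality.
\end{proof}

\subsection{Ergodic theory and Rokhlin's natural extension}

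Let $f$ preserve a $\sigma$-finite measure $\mu$ on a standard Borel space. Its \emph{natural extension} $\tilde f$ is the invertible map induced on the space of backward orbits $\{x_n\}_{n\ge0}$, $f(x_{n+1})=x_n$. It preserves a measure $\tilde\mu$ under which every coordinate has distribution $\mu$ \cite[Sect.~3.1]{Aar}.

\begin{lemma}\label{kac}{\bf (First returns)}
Let $\Phi\ge0$ be integrable, with $\sum_j\Phi(f^jx)=\infty$ almost everywhere. Then almost every point of a measurable set $\tilde A$ of backward orbits returns to $\tilde A$ infinitely often under $\tilde f$. The $m$-th return time $N_m$ satisfies
\[\int_{\tilde A}\sum_{j<N_m}\Phi(f^jx_0)\,d\tilde\mu\le m\int\Phi\,d\mu .\]
\end{lemma}

\begin{proof}
The sets $\tilde f^j(\tilde A\cap\{N_1>j\})$, $j\ge0$, are pairwise disjoint. This gives the inequality for $m=1$, and hence $N_1<\infty$ almost everywhere. The first return map is injective and preserves the measure of sets, so the general case follows.
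\end{proof}

\begin{lemma}\label{cob}{\bf (Sums with zero mean)}
Let $T$ preserve an ergodic probability $\nu$, and let $g\in L^1(\nu)$ have integral zero. Put $S_ng=\sum_{j<n}g\circ T^j$. Either $g=b-b\circ T$ for a measurable function $b$, or $\sup_nS_ng=+\infty$ and $\inf_nS_ng=-\infty$ almost everywhere.
\end{lemma}

\begin{proof}
Suppose that $b=\sup_{n\ge0}S_ng$ is finite on a set of positive measure, and hence almost everywhere. Since $b=\max(0,g+b\circ T)$, the function $e=b-b\circ T-g$ is non-negative. Also $S_ne\le b-S_ng=o(n)$, so $e=0$ by Birkhoff's theorem. For the infimum, replace $g$ by $-g$.
\end{proof}

\section{On the basins and their invariant measures}\label{s3}

In this section and the next, $f$ and $U$ are as in Theorem \ref{A} or \ref{B}. We denote the fixed point by $p$, and we may assume $p=0$. We write $K=\Ch\smallsetminus U$, and $SV$ for the finite set of singular values. Boundaries are taken in $\Ch$, and $\omega_z$ is the harmonic measure of $U$ at $z$. In the transcendental case we disregard the countably many points whose orbit reaches $\infty$. For the local theory of fixed points we refer to \cite{Mil}.

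\subsection{Geometry of the boundary}

\begin{lemma}\label{up}
The set $K$ is uniformly perfect.
\end{lemma}

\begin{proof}
An annulus in $U$ which separates $K$ also separates the Julia set. For rational maps the lemma thus follows from the uniform perfectness of Julia sets \cite{MdR}. We adapt that argument to transcendental $f$.

Let $\gamma\subset U$ be a closed curve of very small hyperbolic length. By the Schwarz lemma, each $\gamma_n=f^n(\gamma)$ lies in a spherical disk $\Delta_n$ of a fixed small radius. Let $\hat\gamma_n$ be the union of $\gamma_n$ and the bounded components of $\C\smallsetminus\gamma_n$.

Since $\Delta_{n+1}$ contains at most one singular value, the components of $f^{-1}(\Delta_{n+1})$ are simply connected subdomains of $\C$. Hence $f(\hat\gamma_n)\subset\Delta_{n+1}$. The connected set $\Ch\smallsetminus\Delta_n$ either lies in $\hat\gamma_n$ or is disjoint from it. In the first case $\infty\in\Delta_n$, and $f$ maps the unit disk into $\Delta_{n+1}$, which is impossible if the radius is small. So $\hat\gamma_n\subset\Delta_n$ for all $n$.

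The boundary of $f(\hat\gamma_n)$ lies in $\gamma_{n+1}$, and $f(\hat\gamma_n)$ misses $\Ch\smallsetminus\Delta_{n+1}$, which lies in the component of $\Ch\smallsetminus\gamma_{n+1}$ containing $\infty$. Therefore $f(\hat\gamma_n)\subset\hat\gamma_{n+1}$. By Montel's theorem $\hat\gamma_0\subset U$, so $\gamma$ is homotopically trivial.
\end{proof}

Since $f$ maps $\partial U$ into itself, uniqueness for the Dirichlet problem gives
\begin{equation}\label{low}
\omega_z(f^{-1}(E))=\omega_{f(z)}(E)\qquad\text{for Borel sets }E\subset\partial U .
\end{equation}
The next lemma proves the assertion about finite order in Theorem \ref{B}.

\begin{lemma}
If $f$ is transcendental of finite order, then $\log^+f^\#\in L^1(\omega_p)$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of zeros and poles, and let $\rho\geq1$ exceed the order. Then $Z$ has $O(R^\rho)$ points in $D(0,R)$. The differentiated Poisson--Jensen formula \cite[Sect.~2.2]{Hay} gives
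\[|f'(z)/f(z)|\le C|z|^\rho\bigl(1+\dist(z,Z)^{-1}\bigr)\]
for large $|z|$. Since $f^\#(z)\le(1+|z|^2)|f'(z)/f(z)|$, it suffices to integrate $\log^+|z|$ and $\log^+\dist(z,Z)^{-1}$. By Lemma \ref{up}, $\omega_p\{|z|>R\}\le CR^{-\alpha}$, and
\[\omega_p\{\dist(z,Z)<t\}\le CR^{-\alpha}+CR^\rho t^\alpha .\]
With $R=t^{-\alpha/(2\rho)}$, the last expression is bounded by a positive power of $t$.
\end{proof}

\subsection{The invariant measure}

\begin{prop}\label{meas}{\bf (Invariant measure and its potential)}
There is a continuous function $M$ on $\Ch\smallsetminus\{p\}$ which vanishes on $K\smallsetminus\{p\}$ and is positive and harmonic on $U\smallsetminus\{p\}$, with the following properties.
\begin{enumerate}[label={\em(\alph*)}]
\item Its Riesz measure $\mu$ on $\partial U\smallsetminus\{p\}$ is $f$-invariant.
\item $M\circ f-M$ is positive and superharmonic on $U\smallsetminus\{p\}$.
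\item For each neighbourhood $V$ of $p$ there is $0\le\Phi\in L^1(\mu)$ such that $\sum_j\Phi(f^jx)=\infty$ almost everywhere, and $\log(f^n)^\#(x)\le\sum_{j<n}\Phi(f^jx)$ for all $n$ and almost every $x\notin V$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ be the Green function of $U$. In the attracting case take $M=G(\cdot,p)$ and $\Phi=1+\log^+f^\#$. Then $\mu=\omega_p$ is invariant by \eqref{low}. The function $M\circ f-M$ is non-negative by Lindel\"of's principle and superharmonic. It tends to $-\log|f'(p)|>0$ at $p$, which gives (b).

In the parabolic case $f$ is rational, $f|_U$ is proper of degree at least $2$, and $f(z)=z+\sigma z^{q+1}+\cdots$ with $\sigma\ne0$.

\medskip\noindent\emph{1. Construction of $M$.}
Take an orbit $z_n=f^n(z_0)$ in $U$, and a point $z_*\in U$ outside it. Put $v_n=G(\cdot,z_n)$ and $t_n=v_n(z_*)$. Properness gives
\begin{equation}\label{push}
\sum_{w\in U,\ f(w)=z}v_n(w)=v_{n+1}(z),
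\end{equation}
counting multiplicities. Since $t_n\to0$, there are infinitely many $n$ with $t_n=\max_{k\ge n}t_k$. Along a subsequence of these, $v_n/t_n$ converges to a positive harmonic function $M$ on $U$.

In a petal which is a half-plane in the Fatou coordinate, the hyperbolic distance from $z_n$ to $z_{n+1}$ tends to $0$. Harnack's inequality, applied in the second variable of $G$, gives $v_{n+1}/v_n\to1$. So \eqref{push} holds with $M$ on both sides, and (b) follows.

\medskip\noindent\emph{2. Boundary behaviour.}
Fix a small $r>0$. In the coordinate $\zeta=-1/(q\sigma z^q)$, the map becomes $F(\zeta)=\zeta+1+o(1)$, and the attracting direction of $U$ becomes the positive axis. For large $R$ put $\zeta_\pm=R\pm3iR$. Let $L\subset U$ be the union of the three segments $[\zeta_-,\zeta_+]$ and $[\zeta_\pm,F^{-1}(\zeta_\pm)]$.

The backward images of the last two segments under the local inverse of $f$ form two curves. They tend to $p$ along the adjacent repelling directions, and they lie in $U$ by connectedness. Together with $L$ and $p$ they form a closed curve $\Gamma\subset D(0,r)$. It crosses the attracting ray exactly once, so it separates $z_n$ from $\Ch\smallsetminus D(0,r)$ for all large $n$.

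Each $w\in\Gamma\smallsetminus\{p\}$ has an iterate $f^j(w)\in L$. For large $n$ in our subsequence, \eqref{push} and Harnack's inequality give
\[v_n(w)\le v_{n+j}(f^jw)\le Ct_{n+j}\le Ct_n .\]
By the maximum principle, $v_n/t_n\le C$ outside $D(0,r)$. By Lemma \ref{holder}, $M$ extends by zero to a continuous function on $\Ch\smallsetminus\{p\}$. We now have $\sum_{f(w)=z}M(w)=M(z)$ for all $z\ne p$, and taking Laplacians proves (a).

\medskip\noindent\emph{3. Integrability.}
Choose $r$ so small that $D(0,r)\subset V$ and $f$ has no other zero in $\overline{D(0,r)}$. Near $p$, the Julia set is tangent to the repelling directions. After decreasing $r$, we thus have
\[\log|f(x)/x|\ge c|x|^q,\qquad \log^+f^\#(x)\le C|x|^q\qquad\text{for }x\in\partial U\cap D(0,r),\ x\ne0.\]
Suppose an orbit enters $D(0,r)$ at the point $f(y)$. By telescoping, the sum of $\log^+f^\#$ during this stay is at most $C\log^+(1/|f(y)|)$. The stay is finite unless $f(y)=p$.

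We can therefore take $\Phi=C(1+\log^+(1/|f|))$ outside $D(0,r)$, and $\Phi=0$ inside. Outside $D(0,r)$ the measure $\mu$ is finite. Its logarithmic potential is locally bounded there, because $M$ is continuous. Hence $\Phi\in L^1(\mu)$.
\end{proof}

\subsection{Nice domains}

\begin{defi}{\bf (Nice domain)}
Let $Y\subset U\cup\{p\}$ be a non-degenerate continuum with $p\in Y$ and $f(Y)\subset Y$. A component $Q$ of $\Ch\smallsetminus Y$ is \emph{nice} if it meets $K$ and $p\notin\overline Q$.
\end{defi}

A nice domain is simply connected, and $\partial Q\subset U$. The set $K_Q=K\cap Q$ is clopen in $K$, so it is uniformly perfect with connected complement. Hence $Q\cap U$ is connected, and $M\in\PP(Q,K_Q)$.

Every compact subset of $U$ lies in some admissible $Y$. Indeed, enlarge it to a continuum in $U$ containing a point together with its image, and then add all forward images and $p$. Recall also that a component of $K$ can be separated from finitely many points in other components by a Jordan curve in $U$.

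\begin{lemma}\label{nice}
There is a nice domain $Q_0$, defined by a continuum $Y_0$, which contains infinitely many components of $K$. For every finite set $Z$ there is a nice domain $Q\subset Q_0\smallsetminus Z$, defined by a continuum $Y\supset Y_0$.
\end{lemma}

\begin{proof}
An invariant attracting basin which is not simply connected is infinitely connected; see \cite[Sect.~7.5]{Bea} and \cite[Thm.~3.1]{BKL}. In this case let $Y_0$ be a small closed disk around $p$.

In the parabolic case, $K$ is disconnected, so a nice domain $Q_0$ exists. If it contained only finitely many components of $K$, one of them, say $X$, would be clopen in $K$, with $p\notin X$ and $\mu(X)>0$. By Lemma \ref{kac}, some point of $\partial X$ returns to $X$ under an iterate $f^k$. Since $\partial X$ is connected, $f^k(\partial X)\subset X$. Then \eqref{low} gives $\omega_z(X)\le\omega_{f^{kn}(z)}(X)$ for all $n$. The right-hand side tends to $0$ because $f^{kn}(z)\to p\notin X$. This is impossible, as $\omega_z(X)>0$.

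For the last claim, choose a component of $K$ in $Q_0$ which misses $Z$. Separate it from $Z\cap K$ by a Jordan curve in $U$. Let $Y$ contain $Y_0$, this curve and $Z\cap U$.
\end{proof}

\section{Generic inverse branches. Theorems \ref{A} and \ref{B}}\label{s4}

The dynamical part of the paper is the following result.

\begin{thm}\label{ind}{\bf (Inverse branches form a conformal system)}
There exist a nice domain $Q\subset\C$, a Jordan domain $D$ with $K_Q\subset D\Subset Q$, and a conformal system on $(D,K_Q)$ consisting of inverse branches of iterates of $f$.
\end{thm}

We first explain how it yields the main theorems.

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $s\in(0,1)$ be given by Theorem \ref{C} for this system. The limit set of a finite subfamily lies in $\partial K_Q\subset\partial U$, and its forward orbit is a hyperbolic set. Hence $s<\dim_{\rm hyp}\partial U$. By Lemma \ref{comp}, the measures $\mu$, $\omega_z$ and the harmonic measure of $\Ch\smallsetminus K_Q$ have the same null sets in $K_Q$. The remaining assertions therefore hold for the restriction of $\omega_z$ to $K_Q$.

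Let $E_Q$ be the set of points of $\partial U$ whose orbit meets $Q$. Almost every point of $K_Q$ returns to $Q$, so $f^{-1}(E_Q)=E_Q$ up to a null set. By \eqref{low}, the harmonic function $z\mapsto\omega_z(E_Q)$ is $f$-invariant. The hyperbolic distance between any two orbits in $U$ tends to $0$, so this function is constant by Harnack's inequality. It tends to $1$ at $K_Q$, and thus $\omega_z(E_Q)=1$.

Suppose $E\subset K_Q$ carries $\omega_z|_{K_Q}$ and $\mathcal H^s(E)=0$. By \eqref{low}, the set $\bigcup_nf^{-n}(E)$ carries $\omega_z$, and it has zero $\mathcal H^s$ measure. If instead $E\subset\partial U$ has dimension smaller than $s$, every set $f^n(E)\cap Q$ is null. Then $\omega_z(E)=0$, again by \eqref{low}.
\end{proof}

\subsection{Proof of Theorem \ref{ind}}

\noindent\emph{1. Choice of the domain.}
Let $Q_0$ be as in Lemma \ref{nice}. By Proposition \ref{meas}(b) we have $M\circ f-M\ge cM$ on the compact set $\partial Q_0$. The minimum principle extends this to $Q_0\cap U$. So there is $\theta<1$ with
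\begin{equation}\label{gain}
M\le M\circ f\quad\text{on }U\smallsetminus\{p\},\qquad M\le\theta\,M\circ f\quad\text{on }Q_0\cap U .
\end{equation}
Fix $k_0$ with $\#SV\cdot\theta^{k_0}/(1-\theta)<1$. Let $Z$ consist of $\infty$ and, for each singular value, the points of its orbit at its first $k_0$ visits to $Q_0$. Take $Q\subset Q_0\smallsetminus Z$ as in Lemma \ref{nice}.

Let $\mathcal G_n$ be the set of univalent inverse branches of $f^n$ on $Q$ whose image meets $U$. Their images are distinct components of $f^{-n}(Q)$. Since $Q\cap U$ is connected and $U$ is invariant, each $\phi\in\mathcal G_n$ satisfies $\phi^{-1}(K)=K_Q$.

As $Y$ is forward invariant, $\phi(Q)$ misses $Y$. Hence $\phi(Q)$ is either contained in $Q$ or disjoint from it, and the same holds for $Q_0$. It follows that, if the images of two branches meet, the image of the branch of higher order is contained in the other.

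We have $M\circ\phi\in\PP(Q,K_Q)$, so Lemma \ref{comp} gives
\begin{equation}\label{dist}
\mu(\phi(E))\asymp\mu(\phi(Q))\,\mu(E),\qquad E\subset K_Q,
\end{equation}
uniformly in $n$ and $\phi\in\mathcal G_n$.

\medskip\noindent\emph{2. Backward orbits which avoid the singular values.}
In the natural extension of $(f,\mu)$ put
\[\tilde A_n=\Bigl\{x_n\in\bigcup_{\phi\in\mathcal G_n}\phi(Q)\Bigr\},\qquad\tilde A=\bigcap_{n\ge0}\tilde A_n .\]
The sets $\tilde A_n$ decrease. If $\phi\in\mathcal G_n$ and $\phi(Q)$ contains no singular value, then all inverse branches of $f$ are defined on $\phi(Q)$. Those whose image meets $\partial U$ give elements of $\mathcal G_{n+1}$. Hence $\tilde\mu(\tilde A_n\smallsetminus\tilde A_{n+1})$ is at most the sum of $\mu(\phi(Q))$ over those $\phi\in\mathcal G_n$ whose image meets $SV$.

Fix $v\in SV$. For each $n$ there is at most one $\phi\in\mathcal G_n$ with $v\in\phi(Q)$, and then $f^n(v)\in Q$. Let $k$ be the number of $j\in[0,n)$ with $f^j(v)\in Q_0$. For these $j$ we have $f^j(\phi(Q))\subset Q_0$, so \eqref{gain} gives $M\circ\phi\le\theta^kM$ on $Q$. By Lemma \ref{comp}(a),
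\[\mu(\phi(Q))\le\theta^k\mu(Q).\]
The choice of $Z$ ensures $k\ge k_0$. Different values of $n$ give different values of $k$, because $Q\subset Q_0$. Summing,
\[\tilde\mu(\tilde A)\ge\Bigl(1-\#SV\sum_{k\ge k_0}\theta^k\Bigr)\mu(Q)>0 .\]
Finally, sum \eqref{dist} over $\mathcal G_n$ and let $n\to\infty$. We obtain
\begin{equation}\label{proj}
\tilde\mu(\tilde A\cap\{x_0\in E\})\asymp\mu(E),\qquad E\subset K_Q .
\end{equation}

\medskip\noindent\emph{3. The system.}
Choose a Jordan domain $D$ with $K_Q\subset D\Subset Q$. The branches with $\phi(Q)\subset Q$ form a normal family. As their order tends to infinity, all limit functions are constant. Otherwise, a sequence of iterates would map a fixed neighbourhood of a point of the Julia set into $Q$, and would be normal there. This contradicts the density of repelling periodic points.

Hence there is $m\ge1$ such that every such branch of order at least $m$ satisfies $\diam\phi(D)<\frac12\dist(K_Q,\partial D)$. Let $\{\phi_i\}$ consist of those branches of order at least $m$ with image in $Q$, whose image does not meet that of another such branch of smaller order. Properties (S1) and (S2) hold by Step 1. Let $\tau(x)$ be the order of $\phi_i$ if $x\in\phi_i(Q)$, and let $\tau(x)=\infty$ if there is no such $i$.

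Suppose that $\{x_n\}$ and $\tilde f^N(\{x_n\})$ both belong to $\tilde A$. Then some $\phi\in\mathcal G_N$ sends $f^N(x_0)$ to $x_0$. Consequently $\tau(x_0)\le N_m$, the $m$-th return time to $\tilde A$. Take $\Phi$ from Proposition \ref{meas}(c), with $V\cap Q=\emptyset$. By \eqref{proj} and Lemma \ref{kac},
\[\int_{K_Q}\sum_{j<\tau(x)}\Phi(f^jx)\,d\mu(x)\le Cm\int\Phi\,d\mu<\infty .\]
Thus $\tau$ is finite almost everywhere, which is (S3). By Koebe's theorem,
\[|\log\diam\phi_i(K_Q)|\le\log^+(f^{\tau(x)})^\#(x)+C\qquad\text{for }x\in\phi_i(K_Q),\]
and (S4) follows. In both properties we may use $\mu$ in place of the harmonic measure of $\Ch\smallsetminus K_Q$, by Lemma \ref{comp}.\hfill$\square$

\section{Harmonic measure of conformal systems. Theorem \ref{C}}\label{s5}

From now on, $\{\phi_i\}$ is a conformal system on $(D,K)$, and $G$ is the Green function of $\Ch\smallsetminus K$ with pole at $\infty$. We write $\PP=\PP(D,K)$, and fix a smooth Jordan domain $D_1\Subset D$ containing $K$. Fix also $z_0\in D$. For a word $w=i_1\dots i_n$, put
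\[\phi_w=\phi_{i_1}\circ\dots\circ\phi_{i_n},\qquad K_w=\phi_w(K),\qquad r_w=|\phi_w'(z_0)| .\]
The set $K_w=K\cap\phi_w(D)$ is clopen in $K$. By (S1) and the Schwarz lemma, $r_w$ tends to $0$ exponentially fast, uniformly in the length of $w$. By Koebe's theorem,
\begin{equation}\label{balls}
K\cap D(x,cr_w)\subset K_w\subset D(x,Cr_w),\qquad x\in K_w .
\end{equation}
Since $G\circ\phi_w\in\PP$ has Riesz measure $E\mapsto\omega(\phi_w(E))$, Lemma \ref{comp} gives
\begin{equation}\label{qb}
\omega(\phi_w(E))\asymp\omega(K_w)\,\omega(E),\qquad G\circ\phi_w\asymp\omega(K_w)\,G\quad\text{on }\overline{D_1}.
\end{equation}

\subsection{Entropy and Lyapunov exponent}\label{erg}

By (S3) and \eqref{qb}, the limit set $\Lambda=\bigcap_n\bigcup_{|w|=n}K_w$ has full measure. As $\omega$ has no atoms, the family has at least two members, which we call $\phi_1$ and $\phi_2$. For $x\in\Lambda$, let $x|n$ be the word of length $n$ with $x\in K_{x|n}$. Define $T=\phi_i^{-1}$ on $\Lambda\cap K_i$.

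By \eqref{qb}, $\omega(T^{-n}E)\asymp\omega(E)$ uniformly in $n$. A weak limit of the Ces\`aro averages of the densities of $T^n_*\omega$ therefore gives an invariant probability $\nu\asymp\omega$. If $E$ is invariant, then $\omega(E\cap K_w)\asymp\omega(E)\omega(K_w)$ for all $w$. The sets $K_w$ generate the Borel sets of $\Lambda$, so $\nu$ is ergodic.

Let $J$ be the logarithm of the Jacobian of $T$ with respect to $\omega$. Almost everywhere, and uniformly in $n$,
\[S_nJ(x)=-\log\omega(K_{x|n})+O(1),\qquad S_n\log|T'|(x)=-\log r_{x|n}+O(1).\]
The function $\log|T'|$ is integrable by (S4). Comparing areas gives $\sum_ir_i^2<\infty$. Since $\omega(K_i)\log(r_i^2/\omega(K_i))\le r_i^2$, the function $J$ is integrable as well. Put
\[h=\int J\,d\nu,\qquad\chi=\int\log|T'|\,d\nu>0,\qquad s=h/\chi .\]
By Birkhoff's theorem, for almost every $x$,
\begin{equation}\label{smb}
-\tfrac1n\log\omega(K_{x|n})\to h,\qquad-\tfrac1n\log r_{x|n}\to\chi .
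\end{equation}
Together with \eqref{balls}, this shows that $\log\omega(D(x,r))/\log r\to s$ as $r\to0$, for almost every $x$. Hence $\dim\omega=s$, and sets of dimension smaller than $s$ are null. Also $s\ge\alpha>0$, because $\omega(K_w)\le Cr_w^\alpha$.

\subsection{The dimension is smaller than one}

\begin{prop}\label{one}
We have $h<\chi$.
\end{prop}

\begin{proof}
For a regular value $t>0$ of $G$, let $\omega_t=\frac1{2\pi}|\nabla G|\,|dz|$ on $\{G=t\}$. This is the harmonic measure of $\{G>t\}$ at $\infty$. Let $N(t)$ be the number of components of $\{G\le t\}$, so that $G$ has $N(t)-1$ critical points in $\{G>t\}$.

The function $\log|\nabla G|+G-t$ is subharmonic in $\{G>t\}$. Its Riesz mass sits at the critical points, and its value at $\infty$ is $\gamma-t$, where $\gamma$ is the Robin constant. The Poisson--Jensen formula gives
\begin{equation}\label{carl}
I(t):=\int\log|\nabla G|\,d\omega_t=\gamma-t+\sum_{\nabla G(z)=0}(G(z)-t)^+=\gamma-t+\int_t^\infty(N(\tau)-1)\,d\tau .
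\end{equation}
Fix $\varepsilon\in(0,1)$, and let $t$ be a regular value with $t\asymp e^{-n(h+2\varepsilon)}$. Call a word of length $n$ \emph{typical} if both quantities in \eqref{smb} are within $\varepsilon$ of their limits. The sets $K_w$ with $w$ typical have total measure $1-o(1)$ as $n\to\infty$.

\medskip\noindent\emph{1. Lower bound.}
By \eqref{qb} there is $c_0\in(0,1)$ with $G\ge c_0\omega(K_w)$ on $\phi_w(\partial D_1)$. So $\phi_w(D_1)$ contains a component of $\{G\le\tau\}$ whenever $\tau<c_0\omega(K_w)$. Let
\[\mathcal W_\tau=\{w\colon\tau<c_0\omega(K_w)\le2\tau\}.\]
By \eqref{qb} there is $n_0$ such that $\omega(K_{ww'})\le\frac12\omega(K_w)$ whenever $|w'|\ge n_0$. Thus every word has at most $n_0$ prefixes in $\mathcal W_\tau$. The words in $\mathcal W_\tau$ with no proper extension in $\mathcal W_\tau$ have disjoint images, so $N(\tau)\ge\#\mathcal W_\tau/n_0$. Integrating,
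\[\int_t^1N(\tau)\,d\tau\ge\frac{c_0}{2n_0}\sum_{c_0\omega(K_w)\ge2t}\omega(K_w).\]
For large $n$ the sum includes all prefixes of typical words. Hence \eqref{carl} gives $I(t)\ge\frac{c_0}{2n_0}n-o(n)$.

\medskip\noindent\emph{2. Upper bound.}
On $\{G=t\}$ we have $|\nabla G|\le2t/\dist(z,K)$ and $t\le C\dist(z,K)^\alpha$. Therefore $\log|\nabla G|\le Cn$ there.

Let $w$ be typical. For large $n$ we have $G>t$ on $\phi_w(\partial D_1)$. Computing the flux through this curve gives $\omega_t(\phi_w(D_1))=\omega(K_w)$. On $\{G=t\}\cap\phi_w(D_1)$, Koebe's theorem and \eqref{qb} give
\[t\le C\omega(K_w)\bigl(\dist(z,K)/r_w\bigr)^\alpha,\]
and so
\[\log|\nabla G|\le\log t-\log r_w+\frac1\alpha\log\frac{\omega(K_w)}t+C\le n(\chi-h+3\varepsilon/\alpha)+C .\]
These sets carry $\omega_t$-measure $1-o(1)$. Hence $I(t)\le n(\chi-h+3\varepsilon/\alpha)+o(n)$. Comparing the two bounds and letting $\varepsilon\to0$, we get $\chi-h\ge c_0/(2n_0)$.
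\end{proof}

\subsection{Comparison with the limit set}

The rest of Theorem \ref{C} depends on the following statement, which is proved in Section \ref{s6}.

\begin{prop}\label{rig}{\bf (Rigidity)}
Consider a conformal system with $\phi_1(z)=\lambda z$, and let $s>0$. There is no $u\in\PP$ such that
\begin{equation}\label{R}
\Delta(u\circ\phi_w)=|\phi_w'|^s\,\Delta u\qquad\text{for all words }w .
\end{equation}
\end{prop}

\begin{lemma}\label{notcob}
The function $g=s\log|T'|-J$ is not of the form $b-b\circ T$ with $b$ measurable.
\end{lemma}

\begin{proof}
Suppose it is. By martingale convergence and \eqref{qb}, we can choose $x\in\Lambda$ such that $b\circ\phi_{x|n}\to b(x)$ in $\omega$-measure. On the other hand,
\[b\circ\phi_w-b=S_{|w|}g\circ\phi_w=\log\frac{\omega(K_w)}{r_w^s}+O(1)\qquad\text{almost everywhere}.\]
Taking $w=x|n$ and letting $n\to\infty$, we see that $b$ is essentially bounded. The measure $m=e^{-b}\omega$ is then finite, and $T$ has Jacobian $|T'|^s$ with respect to it. That is, $m(\phi_w(E))=\int_E|\phi_w'|^s\,dm$.

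Along a subsequence, $L_n=(\phi_{x|n}-x)/r_{x|n}$ converges to a univalent map $L$. The functions $r_{x|n}^{-s}\,G\circ\phi_{x|n}\in\PP$ have Riesz measures
\[e^{b\circ\phi_{x|n}}|L_n'|^s\,m\longrightarrow e^{b(x)}|L'|^s\,m .\]
By Lemma \ref{comp}, there is $u_0\in\PP$ whose Riesz measure is $|L'|^sm$.

The map $\phi_1$ has an attracting fixed point $x_1\in K$, with multiplier $\lambda\ne0$. Its Koenigs function $\kappa=\lim\lambda^{-n}(\phi_1^n-x_1)$ is univalent on $D$. It is bounded, since $\kappa=\lambda^{-1}\kappa\circ\phi_1$. The Riesz measures of $|\lambda|^{-ns}u_0\circ\phi_1^n$ converge to a positive multiple of $|\kappa'|^sm$. So there is $u\in\PP$ with $\mu_u=|\kappa'|^sm$.

Conjugating by $\kappa$ gives a conformal system on $(\kappa(D),\kappa(K))$, by Lemma \ref{comp}. Its first map is $z\mapsto\lambda z$. By the chain rule, $u\circ\kappa^{-1}$ satisfies \eqref{R}, contrary to Proposition \ref{rig}.
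\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Section \ref{erg} and Proposition \ref{one}, $s=\dim\omega$ lies in $(0,1)$, and sets of smaller dimension are null. Since $\int g\,d\nu=0$, Lemmas \ref{cob} and \ref{notcob} show that, almost everywhere,
\[\sup_n\frac{\omega(K_{x|n})}{r_{x|n}^s}=\infty,\qquad\inf_n\frac{\omega(K_{x|n})}{r_{x|n}^s}=0 .\]
The first equality and \eqref{balls} give $\limsup_{r\to0}\omega(D(x,r))/r^s=\infty$ almost everywhere. The set of such points has zero $\mathcal H^s$ measure \cite[Thm.~6.9]{Mat}.

Fix a large $A$. Consider the words with $r_w^s>A\,\omega(K_w)$, none of whose proper prefixes has this property. By the second equality, the corresponding sets $K_w$ partition $K$ up to a null set. So a finite collection $\mathcal F$ of these words has $\sum_{\mathcal F}r_w^s>A$. If $A$ is large enough, Koebe's theorem gives $\sum_{\mathcal F}\inf_K|\phi_w'|^s>1$.

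The finite system $\{\phi_w\}_{w\in\mathcal F}$ has disjoint images and positive pressure at $s$. By Bowen's formula \cite[Chap.~9]{PU}, its limit set has dimension larger than $s$. This set is contained in the limit set of finitely many of the $\phi_i$.
\end{proof}

\section{Rigidity. Proof of Proposition \ref{rig}}\label{s6}

Assume that $u\in\PP$ satisfies \eqref{R}. Note that $0\in K$ and $\phi_2(0)\ne0$. We shall produce two affine contractions under which $u$ is homogeneous, which the next lemma rules out.

\subsection{Three preliminary lemmas}

\begin{lemma}\label{aff}{\bf (Affine systems)}
Let $V\subset D$ be a domain containing $0$, with $V\smallsetminus K$ connected. Let $\psi_1(z)=\lambda z$ and $\psi_2$ be affine contractions mapping $V$ into itself, whose fixed points are distinct and lie in $V$. Let $v$ be continuous on $V$, zero on $K$, and positive and harmonic elsewhere. Then $v$ cannot satisfy $v\circ\psi_j=|\psi_j'|^sv$ for both $j=1,2$.
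\end{lemma}

\begin{proof}
Suppose it does. The $j$-th equation extends $v$ to a continuous function $v_j$ on $\C$. This function is positive and harmonic on the connected set $\Omega_j=\bigcup_n\psi_j^{-n}(V\smallsetminus K)$, and it vanishes elsewhere.

Let $\Omega$ be the component of $\Omega_1\cap\Omega_2$ containing $V\smallsetminus K$. Then $v_1=v_2$ on $\overline\Omega$, so both functions vanish on $\partial\Omega$. Hence $\Omega=\Omega_1=\Omega_2$ and $v_1=v_2$.

The commutator of $\psi_1$ and $\psi_2$ is a translation by some $t\ne0$, and it preserves $v_1$. So do the translations by $\lambda^nt$. The closed group of periods of $v_1$ is thus not discrete, and it contains a line. Therefore $K$ contains a segment through $0$. But $0$ has arbitrarily small clopen neighbourhoods $\lambda^nK$ in $K$.
\end{proof}

\begin{lemma}\label{pair}{\bf (Pairs of potentials)}
Let $u,v$ be real functions in $C^\alpha_{\rm loc}$ with $\Delta v=|k|^2\Delta u$, where $k$ is holomorphic and has no zeros. Put
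\[\xi=v-|k|^2u,\qquad E=\bar k\,\partial u-\partial v/k .\]
Then $E$ is continuous, $\xi\in C^1$, and
\[\db E=\overline{k'}\,\partial u,\qquad\partial\xi=-kE-k'\bar k\,u .\]
\end{lemma}

\begin{proof}
Both identities are direct computations with distributions. Since $\overline{k'}\,\partial u=\partial(\overline{k'}u)$, the first one shows that $E\in C^\alpha_{\rm loc}$. The second then shows that the real function $\xi$ is $C^1$.
\end{proof}

\begin{lemma}\label{flat}{\bf (Flatness)}
Either $K$ lies in a line through $0$, or every $C^1$ function on $D$ which vanishes on $K$ has zero differential on $K$.
\end{lemma}

\begin{proof}
Let $\xi$ be real and $C^1$, vanishing on $K$, with $\nabla\xi(x)\ne0$ for some $x\in K$. Then $x\in\partial K$, which is the support of $\omega$. So the open set $\{\nabla\xi\ne0\}$ meets $\Lambda$, and it contains some $\phi_w(D)$. Replacing $\xi$ by $\xi\circ\phi_w$, we may assume $x=0$.

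For $y\in K$ we have $\xi(\lambda^ny)=0$. Letting $n\to\infty$ along a sequence with $(\lambda/|\lambda|)^n\to1$, we find that $y$ is orthogonal to $\nabla\xi(0)$.
\end{proof}

\subsection{Sets contained in a line}

Suppose that $K\subset\R$, after a rotation. Then $\lambda$ is real. Take a disk $V\subset D$ centered at $0$, and $\psi=\phi_1^n\circ\phi_2$ with $\psi(D)\Subset V$. The map $\psi$ is real on $K$, and hence on $V\cap\R$.

On $V$, replace $u$ by $u(z)+u(\bar z)$. This doubles the Riesz measure, so \eqref{R} still holds for $\phi_1$ and $\psi$. Let $v=u\circ\psi$, and let $k=(\pm\psi')^{s/2}$ be positive on $V\cap\R$. The function $\xi$ of Lemma \ref{pair} is $C^1$, even in $\operatorname{Im}z$, and zero on the perfect set $K$. Hence $\nabla\xi=0$ on $K\cap V$.

The distribution $\Theta=\partial v-k^2\partial u$ satisfies $\db\Theta=0$, because $k^2=|k|^2$ on the support of $\Delta u$. So $\Theta$ is holomorphic in $V$. Call the bounded components of $\R\smallsetminus K$ \emph{gaps}. There is a gap between $\lambda^j\phi_1(0)$ and $\lambda^j\phi_2(0)$ for each $j$, so infinitely many gaps accumulate at $0$.

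On a gap $I\Subset V$, with $\rho=k^2$, we have
\[2\Theta=v_x-\rho u_x=\xi_x+\rho_xu .\]
This tends to $0$ at the endpoints of $I$. Thus $\Theta\equiv0$. Integrating over $I$ gives $\int_I\rho_xu\,dx=0$, so $\rho_x$ has a zero in each such gap. Hence $\rho$ is constant, and $\psi$ is affine.

Now $\xi$ is harmonic in $V$, and its gradient vanishes on $K\cap V$. Therefore $\xi\equiv0$, that is, $u\circ\psi=|\psi'|^su$. In the same way $u\circ\phi_1=|\lambda|^su$. This contradicts Lemma \ref{aff}.

\subsection{Sets not contained in a line}

We now assume the second alternative of Lemma \ref{flat}. Let $\mathcal B=\mathcal B(D,K,u)$ be the vector space of holomorphic functions $a$ on $D$ for which there is a continuous function $E$ on $D$ with
\begin{equation}\label{Beq}
\db E=\bar a\,\partial u\quad\text{in }D,\qquad E=0\quad\text{on }K .
\end{equation}
Such an $E$ is unique, because $K$ is an infinite compact subset of $D$. It belongs to $C^\alpha_{\rm loc}$ by \eqref{beur}.

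\begin{prop}\label{fin}
The space $\mathcal B$ is finite-dimensional.
\end{prop}

We first show how this ends the proof.

\begin{proof}[Proof of Proposition \ref{rig}]
Let $\mathcal A$ be the linear span of the functions $k=(\phi_w')^{s/2}$, including the constant $1$. Apply Lemma \ref{pair} with $v=u\circ\phi_w$. Since $\xi$ vanishes on $K$, so does $\partial\xi$, and hence so does $E$. Thus $k'\in\mathcal B$. By Proposition \ref{fin}, $\mathcal A$ has finite dimension $d$.

The injective linear map $k\mapsto(k\circ\phi_i)(\phi_i')^{s/2}$ preserves $\mathcal A$. So the Wronskian $W\not\equiv0$ of a basis satisfies
\[(W\circ\phi_i)\,(\phi_i')^{(ds+d(d-1))/2}=c_iW,\qquad c_i\ne0 .\]
For $i=1$, this forces $W$ to be a monomial $cz^\ell$. Evaluating the equation for $i=2$ at $0$ gives $\ell=0$, because $\phi_2(0)\ne0$. The exponent is positive, so $\phi_2$ is affine.

For $i=1,2$, the function $u\circ\phi_i-|\phi_i'|^su$ is now harmonic in $D$ and zero on $K$. By Lemma \ref{flat} its gradient vanishes on $K$, so the function is identically zero. This contradicts Lemma \ref{aff}.
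\end{proof}

\subsection{Proof of Proposition \ref{fin}}

Suppose that $\mathcal B$ has infinite dimension.

\medskip\noindent\emph{1. A local estimate.}
Let $(a,E)$ satisfy \eqref{Beq}, let $x\in K$, and let $r$ be small. Put $N(r)=\sup_{D(x,r)}|E|$. We claim that there is a constant $C_1$, depending only on $K$, such that for every positive number $A\ge C_1\sup_{D(x,4r)}|a|\,\sup_{D(x,4r)}u$,
\begin{equation}\label{two}
|E(z)|\le2A\Bigl(1+\frac{N(r)}A\Bigr)^{\beta(z)},\qquad\beta(z)=C\Bigl(\frac{|z-x|}r\Bigr)^\alpha,\qquad z\in D(x,r).
\end{equation}
Indeed, take a standard cutoff $\eta$, equal to $1$ on $D(x,r)$ and supported in $D(x,2r)$. By \eqref{beur} and \eqref{hol}, the function $E^0=\mathcal S(\eta\bar au)$ satisfies $|E^0|\le A$. The difference $E-E^0$ is holomorphic in $D(x,r)$. It is bounded by $A+N(r)$ there, and by $A$ on $K$. Applying Lemma \ref{holder} to $\log(|E-E^0|/A)$ gives \eqref{two}.

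\medskip\noindent\emph{2. Rescaling at a generic point.}
Take an infinite linearly independent sequence in $\mathcal B$. The Wronskians of its initial segments have countably many zeros altogether. The limit set of $\{\phi_1,\phi_2\}$ is uncountable, so it contains a point $x$ at which none of them vanishes. For every $j\ge0$ there is then $a_j\in\mathcal B$ with
\[a_j(z)=(z-x)^j+O(|z-x|^{j+1}).\]
Let $E_j$ be the corresponding solution of \eqref{Beq}, and write $r_n=r_{x|n}$. Only two maps are involved, so $r_{n+1}\asymp r_n$.

By \eqref{R}, the Riesz measure of $u\circ\phi_{x|n}$ has mass comparable to $r_n^s$. Lemma \ref{comp} and Koebe's theorem then give $\sup_{D(x,r)}u\le Cr^s$. We can thus apply \eqref{two} to $E_j$ with $A=A(r)=C_jr^{s+j}$. Choose $\vartheta\in(0,1)$ with $\beta\le1/2$ on $D(x,\vartheta r)$. The ratio $X(r)=N(r)/A(r)$ satisfies
\[X(\vartheta r)\le2\vartheta^{-s-j}(1+X(r))^{1/2},\]
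so it stays bounded as $r\to0$. That is, $|E_j(z)|\le C_j'|z-x|^{s+j}$ near $x$.

Consequently, the functions
\[r_n^{-s}u(x+r_nz),\qquad r_n^{-s-j}E_j(x+r_nz)\]
are locally bounded in $\C$, uniformly in $n$. They are equicontinuous by \eqref{hol} and the decomposition in Step 1. Pass to a diagonal subsequence along which they converge to $u^*$ and $E_j^*$, and along which $(\phi_{x|n}-x)/r_n$ converges to a univalent map $L$ on $D$.

Put $D^*=L(D)$ and $K^*=L(K)$. By Lemma \ref{comp}, the function $u^*\circ L=\lim r_n^{-s}u\circ\phi_{x|n}$ belongs to $\PP$. Moreover, $E_j^*=0$ on $K^*$, and $\db E_j^*=\bar z^j\partial u^*$. So $\mathcal B(D^*,K^*,u^*)$ contains all polynomials.

For the rest of the proof we drop the stars, and we transport $D_1$ and the sets $K_w$ by $L$. We no longer use \eqref{R}. The estimate \eqref{two} and the second alternative of Lemma \ref{flat} remain valid.

\medskip\noindent\emph{3. A multiplicative identity.}
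For a polynomial $P$, let $E[P]$ be the continuous function which vanishes on $K$ and satisfies $\db E[P]=-P'(\bar z)\,\partial u$. The function
\[F[P]=P(\bar z)\,\partial u+E[P]\]
is holomorphic in $D\smallsetminus K$ and linear in $P$, and $F[1]=\partial u$. For two polynomials $P_1,P_2$, put
\[R=E[P_1P_2]-P_1(\bar z)E[P_2]-P_2(\bar z)E[P_1].\]
Then $\db R=-P_1'(\bar z)E[P_2]-P_2'(\bar z)E[P_1]$ belongs to $C^\alpha_{\rm loc}$. Hence $R\in C^1$, and $|R|\le C\dist(z,K)$ near $K$. Also $|\partial u|\le u/\dist(z,K)$ near $K$. Therefore
\[F[P_1P_2]F[1]-F[P_1]F[P_2]=R\,\partial u-E[P_1]E[P_2]\]
tends to $0$ at $K$.

Extended by zero, this function is continuous on $D$ and holomorphic off its zero set. By Rad\'o's theorem it is holomorphic in $D$. As it vanishes on $K$, it is identically zero.

It follows that $F[P]=P(S)\,\partial u$ for all $P$, where $S=F[z]/\partial u$ is meromorphic in $D\smallsetminus K$. Since $S^n\partial u$ is holomorphic there for every $n$, the function $S$ has no poles.

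\medskip\noindent\emph{4. Boundary values of $S$.}
Fix $y\in K$, and let $E_n=E[(z-\bar y)^n]$. Outside $K$,
\[E_n=\bigl((S-\bar y)^n-(\bar z-\bar y)^n\bigr)\,\partial u .\]
Thus $|E_n|\le C^n$ on $\partial D_1$. As in Step 1, $E_n$ differs from a function holomorphic near $\overline{D_1}$ by a Beurling transform, which is bounded by $C^n$. The maximum principle gives $|E_n|\le C_0^n$ on $D_1$, for some $C_0$.

Fix a small $r$ with $8r<C_0$. For large $n$, apply \eqref{two} at $y$, with $a=-n(z-y)^{n-1}$ and $A=(8r)^n$. Taking $n$-th roots, we obtain
\[|S(z)-\bar y|\le8r\,(C_0/8r)^{\beta(z)}\]
for all $z\in D(y,r)\smallsetminus K$ with $\partial u(z)\ne0$. By continuity this holds for all $z\in D(y,r)\smallsetminus K$. Let $z\to y$, and then $r\to0$. We conclude that $S(z)\to\bar y$ as $z\to y$. In other words, $S$ is a Schwarz function for $K$.

\medskip\noindent\emph{5. Contradiction.}
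Let $H=S-\bar z$ on $D\smallsetminus K$, and $H=0$ on $K$. This function is continuous, and harmonic off $K$. By the maximum principle, $|H|\le Cu$ on $D_1$. The functions $Cu\pm\operatorname{Re}H$ and $Cu\pm\operatorname{Im}H$ are then subharmonic in $D_1$. Hence $\Delta H$ is a complex measure which is absolutely continuous with respect to $\mu_u$.

Each $K_w$ is clopen in $K$. Take a test function $\eta$ equal to $1$ near $K_w$ and to $0$ near $K\smallsetminus K_w$. Its gradient is supported away from $K$, where $\db H=-1$. Therefore
\[\Delta H(K_w)=-4\iint\db H\,\partial\eta=4\iint\partial\eta=0 .\]
By (S3) and Lemma \ref{comp}, the sets $K_w$ generate the Borel sets of $K$ up to $\mu_u$-null sets. So $\Delta H=0$, and $H$ is harmonic in all of $D$. By analyticity, $\db H\equiv-1$.

Thus $H$ is a smooth function which vanishes on $K$ and whose differential vanishes nowhere. This contradicts the second alternative of Lemma \ref{flat}. Proposition \ref{fin} is proved, and with it Theorem \ref{C}.\hfill$\square$

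\section{Application: arbitrary Fatou components. Corollary \ref{D}}\label{s7}

For finitely connected components we use the following known results.

\begin{thm}\label{known}{\bf (Finitely connected components)}
Let $f$ be a rational map of degree at least $2$, and let $U$ be an invariant Fatou component.
\begin{enumerate}[label={\em(\alph*)}]
\item If $U$ is a simply connected attracting basin {\em\cite[Thm.~A]{Prz06}} or a simply connected parabolic basin {\em\cite[Thm.~1.4]{GX}}, then either $\dim_{\rm hyp}\partial U>1$, or $\partial U=\mathcal J(f)$ is a circle or a circular arc.
\item If $U$ is a Siegel disk or a Herman ring, then $\dim_{\rm hyp}\mathcal J(f)>1$ {\em\cite[Thm.~1.3]{GX}}.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Corollary \ref{D}]
By Sullivan's theorem, an iterate of $f$ maps $U$ properly onto a periodic component $U'$. This iterate carries harmonic measure to harmonic measure, so $\dim\omega_U=\dim\omega_{U'}$. By the Riemann--Hurwitz formula, $U$ is finitely connected if and only if $U'$ is. We may therefore assume that $U$ is invariant.

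If $U$ is an attracting or parabolic basin which is not simply connected, then it is infinitely connected, and all the claims follow from Theorem \ref{A}. Otherwise $U$ is simply connected or a Herman ring. Then $\dim\omega_U=1$ by Makarov's theorem \cite{Mak}, applied to each boundary component, and the claims follow from Theorem \ref{known}.
\end{proof}

\end{document}
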